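\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BS}{{\mathbb S}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
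\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fe}{{\mathfrak e}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\rd}{{\rm d}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\gr}{gr}

\title[Conic connections of affine type]{Characteristic conic connections of affine type\\ and moduli of bundles on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the bracket-generating isotrivial cone structures with a characteristic conic connection whose fiber is a Hermitian symmetric space of affine type. These fibers include products of two quadrics and the highest weight varieties of seven exceptional symmetric spaces. Every such structure determines a pointed projective curve and a sheaf of Lie algebras on it, parahoric at the marked point. The structure is locally a deformation space of this sheaf, with cones tangent to Hecke curves. As an application, we obtain a recognition theorem for moduli spaces of parahoric bundles in terms of their varieties of minimal rational tangents, and we show that every nonsingular pointed curve occurs.
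\end{abstract}

\keywords{Cone structures, affine Lie algebras, Hecke curves, minimal rational curves, varieties of minimal rational tangents}

\maketitle

\medskip
MSC2020: 53C10, 14M22, 14H60, 17B67

\bigskip
{\bf Convention}
\begin{itemize}
\item[1.] Manifolds, maps and Lie algebras are complex, and maps between manifolds are holomorphic.
\item[2.] For a submanifold $Z\subset\BP V$, we write $\widehat Z\subset V$ for its affine cone, $\check Z=\widehat Z\setminus 0$, and $T_z\widehat Z\subset V$ for the affine tangent space at $z\in\check Z$. The group of linear automorphisms of $\widehat Z$ is $\Aut(\widehat Z)$.
\item[3.] A function with values in a space of formal Laurent series is holomorphic if all its coefficients are holomorphic and its pole order is locally bounded.
\end{itemize}

\section{Introduction}

A cone structure on a manifold $M$ assigns to each point $x$ a projective submanifold $\sC_x\subset\BP T_xM$. It is $Z$-isotrivial if every $\sC_x$ is isomorphic, inside its linear span, to a fixed $Z\subset\BP V$. The main examples are the varieties of minimal rational tangents (VMRT) of uniruled projective manifolds. They come with a characteristic conic connection, whose geodesics are the minimal rational curves. A basic problem is to classify, for a given $Z$, the $Z$-isotrivial cone structures that admit a characteristic conic connection (see Question 1.4 of \cite{FH} and the introduction of \cite{Liu}).

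For homogeneous $Z$, the known answers are close to homogeneous geometry. Mok \cite{Mok} and Hong and Hwang \cite{HH} recognized rational homogeneous spaces of long root type from their VMRT, and Hwang and Neusser \cite{HN} gave local versions of these theorems. \v Cap and Neusser \cite{CN} related subadjoint varieties to special symplectic connections. Hwang and Li \cite{HL} found a criterion on $Z$ which produces a torsion-free principal connection. They deduced that for most adjoint varieties there are just two structures: the flat one and the one on the simple group. Liu \cite{Liu} has since determined all flag varieties satisfying this criterion. The list is short and misses the VMRT of most symmetric spaces, for which he asks for a more complete answer.

We solve the problem for a class of varieties containing most of these missing cases. Let $Z$ be a product of irreducible compact Hermitian symmetric spaces, in its minimal embedding. Take the Dynkin diagram of $\Aut(Z)$, and join one new node by simple edges to the nodes defining $Z$. When the resulting diagram is of finite type, $Z$ is the VMRT of a rational homogeneous space. We say that $Z$ is {\em of affine type} when the resulting diagram is affine. The new node then defines an automorphism of order $m\geq2$ of a simple Lie algebra $\fg$. The varieties of affine type are the following, where $\BS_k$ is the spinor variety of ${\rm Spin}(2k)$.

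\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{c|c|l}
$m$&$\fg$&$Z$\\ \hline
2&$\mathfrak{so}_{a+b}$&$\Q^{a-2}\times\Q^{b-2}$, \ $a,b\geq4$\\
2&$\textsf F_4$&$\BP^1\times\LG(3,6)$\\
2&$\textsf E_6$&$\BP^1\times\Gr(3,6)$, \ $\LG(4,8)$\\
2&$\textsf E_7$&$\BP^1\times\BS_6$, \ $\Gr(4,8)$\\
2&$\textsf E_8$&$\BP^1\times\textsf E_7/P_7$, \ $\BS_8$\\ \hline
3&$\textsf E_6$&$\BP^2\times\BP^2\times\BP^2$\\
3&$\textsf E_7$&$\BP^2\times\Gr(2,6)$\\
3&$\textsf E_8$&$\BP^2\times\textsf E_6/P_1$, \ $\Gr(3,9)$\\ \hline
4&$\textsf E_7$&$\BP^1\times\BP^3\times\BP^3$\\
4&$\textsf E_8$&$\BP^3\times\BS_5$, \ $\BP^1\times\Gr(2,8)$\\
5&$\textsf E_8$&$\BP^4\times\Gr(2,5)$\\
6&$\textsf E_8$&$\BP^1\times\BP^2\times\BP^5$
\end{tabular}
\end{center}

The rows with $m=2$ are the highest weight varieties of the symmetric spaces ${\rm SO}(a+b)/{\rm SO}(a)\times{\rm SO}(b)$, FI, EII, EI, EVI, EV, EIX and EVIII. They are the VMRT of the wonderful compactifications of these spaces (see \cite{BKP}). No variety in the table satisfies the criterion of Hwang and Li.

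The answer for these varieties is given by algebraic curves. A {\em Hecke datum} $(\Sigma,o,\sA,\fa)$ consists of an integral projective curve $\Sigma$, a nonsingular point $o$, and a sheaf of Lie algebras $\sA$ on $\Sigma$ whose completion at $o$ is the parahoric algebra of the new node. The last entry $\fa$ is a Lie algebra of symmetries of dimension at most two, which is zero unless $\Sigma$ is rational. These data are subject to a vanishing condition (Definition \ref{d.Hecke}). Regluing $\sA$ at $o$ gives a germ of manifold with tangent space $H^1(\Sigma,\sA)/\fa$. The directions of the Hecke curves at $o$ form a $Z$-isotrivial cone structure on it, which we call the {\em Hecke structure} of the datum. If $\sA$ is the Lie algebra of a smooth affine group scheme and $\fa=0$, this germ is the local moduli space of torsors under that group scheme.

A cone structure is {\em bracket-generating} if the linear spans of its cones form a bracket-generating distribution. Our main result is the following. See Theorem \ref{t.curve} for the precise form.

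\begin{theorem}\label{t.main}
Let $Z$ be of affine type. Every germ of a bracket-generating $Z$-isotrivial cone structure with a characteristic conic connection is the Hecke structure of a Hecke datum, which is unique up to isomorphism. Conversely, the Hecke structure of any Hecke datum is such a germ.
\end{theorem}

The dimension of the manifold is arbitrary here, and no curve is visible in the hypothesis. Theorem \ref{t.main} is thus both a recognition theorem and a local Torelli theorem for these moduli spaces. When the cones span the tangent spaces, as in \cite{HL}, the curve is very special.

\begin{theorem}\label{t.genus1}
In Theorem \ref{t.main}, suppose that the cones span the tangent spaces. Then $\Sigma$ has geometric genus at most one, and it is rational if $m\geq4$. For each $Z$ with $m=2$, there is a one-parameter family of pairwise non-isomorphic structures of this kind.
\end{theorem}

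So the dichotomy found by Hwang and Li for group manifolds does not persist for these symmetric spaces. The flat structure and the symmetric one are two of the data on $\BP^1$ (Example \ref{ex.sym}). For minimal rational curves we obtain the following; see Theorems \ref{t.vmrt} and \ref{t.realize}.

\begin{theorem}\label{t.vmrt1}
Let $Z$ be of affine type. Let $X$ be a smooth projective variety whose VMRT-structure is $Z$-isotrivial and bracket-generating at general points. The second condition always holds when $b_2(X)=1$.
\begin{itemize}
\item[(a)] The VMRT-structure at a general point is a Hecke structure, and its pointed curve $(\Sigma,o)$ does not depend on the point.
\item[(b)] The Hecke datum determines the germ of a general minimal rational curve. Among varieties with $b_2=1$, it determines $X$.
\item[(c)] Every nonsingular pointed projective curve arises from some $X$.
\end{itemize}
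\end{theorem}

We do not decide which Hecke data come from Fano manifolds of Picard number one. We also do not treat fibers with a Veronese factor, such as the VMRT of the Cayley Grassmannian.

\medskip
The proof gives up the search for a torsion-free connection. We construct a partial connection with values in a twisted loop algebra, which is flat only on the planes tangent to the cones. Section \ref{s.affine} proves the cohomology vanishing needed for this. Such cohomology was computed for the nilradical of a Borel subalgebra by Feigin and Fialowski \cite{FF}; we give a direct proof in our setting, modeled on Demazure's proof of Bott's theorem \cite{De}. The connection is built in Section \ref{s.Lax}, whose first step adapts Theorems 1.1 and 1.2 of \cite{HL}. It generalizes the Lax pair of a symmetric space (see \cite{Te}). In Section \ref{s.holonomy} we show that its holonomy algebra is a complete invariant. Section \ref{s.curve} recovers the curve from this algebra, by the method of multipliers of Ostapenko \cite{Os} and Abedin \cite{Ab} and the Krichever dictionary \cite{Mu}. Section \ref{s.vmrt} contains the application to minimal rational curves. Hecke curves were introduced by Narasimhan and Ramanan \cite{NR}; see \cite{HR} for their role as minimal rational curves on moduli spaces of vector bundles.

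\section{Gradations of affine Lie algebras}\label{s.affine}

From now on, $Z\subset\BP V$ is one of the varieties in the table.

\begin{notation}\label{n.affine}
Let $\alpha_i$ be the simple roots of the affine diagram, $e_i,f_i$ the Chevalley generators, and $\delta$ the primitive imaginary root. Denote the new node by $\nu$ and call its neighbors {\em marked}. The diagram is a tree, and $\alpha_\nu$ and the marked roots have maximal length. Each component of the complement of $\nu$ has one marked root, which has coefficient $1$ in the highest root of that component.

Let $\sigma$ be the automorphism of $\fg$ with Kac coordinates $1$ at $\nu$ and $0$ elsewhere. Let $\fg=\bigoplus_{i\in\Z/m}\fg_i$ be its eigenspace decomposition, and put $\fk=\fg_0$ and $s=t^m$. Define
$$\fl:=\Big\{\sum_{i\gg-\infty}y_it^i\ \Big|\ y_i\in\fg_i\Big\},\qquad \fd:=\C[[s]]\,t\p_t,\qquad \fe:=\fl\rtimes\fd .$$
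We write $\fl_i,\fe_i$ for the parts of degree $i$ in $t$, and $\fl^i,\fe^i$ for the parts of degree $\geq i$. Put $\fn:=\bigoplus_{i<0}\fl_i$, so that $\fe=\fn\oplus\fe^0$.
\end{notation}

We recall the following from Chapters 6 and 8 of \cite{Kac}. The algebra $\bigoplus\fl_i$ is the derived affine algebra modulo its center, and the degree of a root is its coefficient at $\alpha_\nu$. The $\fk$-module $V:=\fl_{-1}$ is irreducible with highest weight vector $f_\nu$, and $Z\subset\BP V$ is its highest weight variety. The roots of the form $\alpha_\nu+k\delta$ have degrees $\equiv1$ modulo $m$ and multiplicity one. The algebra $\fe_0=\fk\oplus\C t\p_t$ is the Lie algebra of $\Aut(\widehat Z)$.

Let $S\subset\wedge^2V$ be the kernel of the bracket $\wedge^2V\to\fl_{-2}$, and put $S_3:=\wedge^3V\cap(V\otimes S)$. For $h\in\Z$, consider the complex
\begin{equation}\label{e.complex}
\fe_h\stackrel{\p}{\longrightarrow}\Hom(V,\fe_{h-1})\stackrel{\p}{\longrightarrow}\Hom(S,\fe_{h-2})\stackrel{\p}{\longrightarrow}\Hom(S_3,\fe_{h-3}),
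\end{equation}
where $\p\eta(v)=[v,\eta]$, $\p\varphi(v\wedge w)=[\varphi(v),w]+[v,\varphi(w)]$ and $\p\kappa(\sum v_a\otimes y_a)=\sum[v_a,\kappa(y_a)]$. Denote by $H^0_h,H^1_h,H^2_h$ its cohomology at the first three terms.

\begin{lemma}\label{l.S}
\begin{itemize}
\item[(i)] The Lie algebra $\fn$ is generated by $V$ with defining relations $S$.
\item[(ii)] The space $S$ is spanned by the vectors $z\wedge u$ with $z\in\check Z$ and $u\in T_z\widehat Z$.
\item[(iii)] For $q\leq2$, the space $H^q_h$ is the part of degree $h$ of $H^q(\fn,\bigoplus\fe_i)$.
\end{itemize}
\end{lemma}

\begin{proof}
By the theorem of Garland and Lepowsky \cite{GL}, the highest weights of the $\fk$-module $H_q(\fn,\C)$ are the negatives of the sums of those inversion sets of size $q$ which consist of roots of positive degree. For $q=1,2,3$ these sets are
$$\{\alpha_\nu\},\qquad\{\alpha_\nu,\alpha_\nu+\alpha_j\},\qquad\{\alpha_\nu,\alpha_\nu+\alpha_j,\gamma\},$$
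with $j$ marked. Here $\gamma$ is either $\alpha_\nu+\alpha_{j'}$ for another marked node $j'$, or $\alpha_\nu+\alpha_j+\alpha_i$ for a neighbor $i\neq\nu$ of $j$. So $H_q(\fn,\C)$ lies in degree $-q$ for $q\leq3$. This gives (i). It also shows that the minimal resolution of $\C$ over $U=U(\fn)$ begins with the Koszul complex $U\otimes S_3\to U\otimes S\to U\otimes V\to U$, which gives (iii).

The highest weight vectors of $S$ are the $f_\nu\wedge[f_j,f_\nu]$, and they have the form in (ii). Conversely, every positive root $\gamma$ of $\fk$ has $\langle\gamma,\alpha_\nu^\vee\rangle\in\{0,-1\}$. Hence $(\ad f_\nu)^2\fk=0$, that is, $f_\nu\wedge T_{f_\nu}\widehat Z\subset S$. Now (ii) follows by homogeneity.
\end{proof}

\begin{proposition}\label{p.vanish}
We have $H^0_h=0$ for all $h$, and $H^1_h=H^2_h=0$ for $h\geq0$.
\end{proposition}

\begin{proof}
An element of $\fe$ commuting with $V$ commutes with $\fn$, hence is zero. So $H^0=0$.

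We first look at $\fk$-invariant classes. The highest weights $-2\alpha_\nu-\alpha_j$ of $S$ have squared length $3|\alpha_\nu|^2$, so they are longer than all weights of $\fe$. Thus $\Hom_\fk(S,\fe)=0$, and $H^2$ has no invariants. A $\fk$-homomorphism $V\to\fe_{h-1}$ sends $f_\nu$ to a root vector of some $-\alpha_\nu+k\delta$. So $\Hom_\fk(V,\fe_{h-1})$ vanishes unless $m$ divides $h$, and has dimension at most one. For $h\geq0$ divisible by $m$, it is spanned by $\p(t^{h+1}\p_t)$. Therefore
\begin{equation}\label{e.inv}
(H^1_h)^\fk=0\ \mbox{ for } h>-m,\qquad (H^2_h)^\fk=0\ \mbox{ for all }h.
\end{equation}

Let $W$ be the graded dual of $\bigoplus\fe_i$. It is an integrable weight module for the affine algebra, and $H^q_h$ is dual to the part of degree $-h$ of $H_q(\fn,W)$. Let $\fu$ be the sum of all negative root spaces, and write $F_q(\chi)$ for the weight space $H_q(\fu,W)_\chi$. If $\chi$ is dominant for $\fk$, then $F_q(\chi)$ is the space of highest weight vectors of weight $\chi$ in $H_q(\fn,W)$. This follows from the Hochschild--Serre spectral sequence and Kostant's theorem for $\fk$. Note also that $F_0=0$, since $H^0=0$.

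For any node $i$, write $\fu=\C f_i\ltimes\fu_i$, where $\fu_i$ is the sum of the other negative root spaces. The homology $H_*(\fu_i,W)$ is a sum of finite-dimensional modules over the $\mathfrak{sl}_2$ of the node $i$. For an irreducible such module of highest weight $\chi$, the $\C f_i$-homology is one line of weight $\chi$ in degree $0$ and one line of weight $s_i\cdot\chi:=\chi-(\langle\chi,\alpha_i^\vee\rangle+1)\alpha_i$ in degree $1$. Hence
\begin{equation}\label{e.Dem}
F_q(\chi)=0\ \mbox{ if }\langle\chi,\alpha_i^\vee\rangle=-1,\qquad F_q(\chi)\cong F_{q-1}(s_i\cdot\chi)\ \mbox{ if }\langle\chi,\alpha_i^\vee\rangle\leq-2 .
\end{equation}
All weights lie in the root lattice, whose only dominant elements are the multiples of $\delta$. By (\ref{e.Dem}) and $F_0=0$, we have $F_1(\chi)=0$ unless $\chi\in\Z\delta$. So $H^1$ is $\fk$-invariant, and it vanishes in degrees $>-m$ by (\ref{e.inv}).

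Finally, let $\chi$ be dominant for $\fk$ with $F_2(\chi)\neq0$. By (\ref{e.inv}) it is not in $\Z\delta$, so $\langle\chi,\alpha_\nu^\vee\rangle<0$. By (\ref{e.Dem}), $\chi'=s_\nu\cdot\chi$ satisfies $F_1(\chi')\neq0$. Then $\chi'\in\Z\delta$ and $\chi=\chi'-\alpha_\nu$. Thus the corresponding class in $H^2$ has degree at most $-m+1<0$.
\end{proof}

The next lemma deals with torsion, for which no cocycle condition will be available.

\begin{lemma}\label{l.torsion}
\begin{itemize}
\item[(i)] The natural map $\Hom(V,\fe_0)\to H^0(Z,TZ(1))$ is surjective.
\item[(ii)] Let $\tau\in\Hom(S,V)$ satisfy $\tau(z\wedge u)\in T_z\widehat Z$ for all $z\in\check Z$ and $u\in T_z\widehat Z$. Then $\tau=\p\varphi$ for some $\varphi\in\Hom(V,\fe_0)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $Z=\prod Z_j$ and $TZ=\bigoplus T_j$. The homogeneous bundle $T_j(1)$ is irreducible, so $H^0(Z,T_j(1))$ is irreducible by Bott's theorem. The $j$-th simple factor of $\fk$ contributes nonzero sections of it. This proves (i).

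Let $\lambda$ be the highest weight of $V$. Since $\langle\lambda-\alpha_j,\alpha_j^\vee\rangle=-1$, Bott's theorem shows that $T^*Z_j(1)$ has no cohomology. Thus
\begin{equation}\label{e.Bott}
H^0(Z,T^*Z(1))=H^1(Z,T^*Z(1))=0 .
\end{equation}
Reducing $\tau(z\wedge u)$ modulo $z$ gives a section $\bar\tau$ of $\End(TZ)(1)$. If $\bar\tau=0$, then $\tau$ defines a section of $T^*Z(1)$, so $\tau=0$ by (\ref{e.Bott}) and Lemma \ref{l.S} (ii).

Let $\sB\subset\fe_0\otimes\sO_Z$ be the bundle whose fiber $\fb_z$ is the stabilizer of the line $\C z$. Its nilradical is $T^*Z$; let $\sL$ be the reductive quotient. Let $\sL'\subset\End(TZ)$ be the image of the isotropy representation. We claim that $\bar\tau$ has values in $\sL'(1)$. For $j\neq j'$, the bundle $T_j^*\otimes T_{j'}(1)$ has no sections, as $T^*Z_j(1)$ has none. If $Z_j$ is a projective space, then $\End(T_j)\subset\sL'$. Otherwise, one sees from the list of Hermitian symmetric spaces that the complement of $\sL'$ in $\End(T_j)$ is irreducible. It is the Cartan product of $T_j$ and $T_j^*$, of highest weight $\theta_j-\alpha_j$, where the highest root $\theta_j$ is orthogonal to $\alpha_j$. As $\langle\theta_j-\alpha_j+\lambda,\alpha_j^\vee\rangle=-1$, its twist by $\sO(1)$ has no sections. This proves the claim.

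Now take $\varphi\in H^0(Z,\sB(1))\subset\Hom(V,\fe_0)$. Then $\varphi(z)z=c(z)z$ on $\widehat Z$ for a linear form $c$. Differentiating along $u\in T_z\widehat Z$ gives
$$\p\varphi(z\wedge u)=\varphi(z)u-\varphi(u)z\equiv2\varphi(z)u-c(z)u\mod z .$$
So $\p\varphi$ satisfies the hypothesis on $\tau$. Moreover, $\overline{\p\varphi}$ is the image of $\varphi$ under the bundle map $\sL\to\sL'$ which sends an element $B$ with $Bz=cz$ to $2B-c$. This map is surjective: it is twice the isotropy representation on the semisimple part, and the center of $\sL$, which contains the scalars, maps onto the center of $\sL'$. It splits because $\sL$ is completely reducible. By (\ref{e.Bott}), every section of $\sL(1)$ lifts to $\sB(1)$. So we can choose $\varphi$ with $\overline{\p\varphi}=\bar\tau$, and then $\p\varphi=\tau$.
\end{proof}

\begin{lemma}\label{l.P}
The group $G_0:=\Aut(\widehat Z)$ acts on $\fe$ by graded automorphisms. The group of all filtration-preserving automorphisms of $\fe$ is $P:=G_0\ltimes\exp(\fe^1)$.
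\end{lemma}

\begin{proof}
By Lemma \ref{l.S}, $G_0$ acts on $\fn\oplus\fe_0$. By Proposition \ref{p.vanish}, for $h\geq1$ the space $\fe_h$ is the space of derivations $\fn\to\fe$ of degree $h$. So the action extends to $\fe$ by induction on $h$.

If $\phi$ preserves the filtration, then $\gr\phi$ acts on $V$ normalizing $\fe_0$, so it preserves $\widehat Z$. After composing with an element of $G_0$, we may assume that $\gr\phi$ is the identity on $V$. It is then the identity on $\fe$, since $H^0=0$. The leading term of $\phi-1$ is a derivation of positive degree, which is inner because $H^1$ and $H^0$ vanish. Removing such terms successively gives $\phi\in\exp(\fe^1)$.
\end{proof}

\begin{notation}\label{n.q}
For $z\in\check Z$, put $\fq:=\C z\oplus\fb_z\oplus\fe^1$. When $z=f_\nu$, grade $\fe$ by the sum of the coefficients of the marked roots. This gradation has finite-dimensional pieces, and $\fq$ is its nonnegative part, because the support of a root is connected. So for every $z$ the space $\fq$ is a Lie algebra. It is the semidirect product of a finite-dimensional reductive algebra containing $z$ and a pro-nilpotent ideal $\fq_+\subset\fe^0$.
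\end{notation}

\section{Lax connections on cone structures}\label{s.Lax}

\begin{definition}\label{d.cone}
Let $M$ be a manifold with $\dim M\geq\dim V$.
\begin{itemize}
\item[(i)] A {\em $Z$-isotrivial cone structure} is a submanifold $\sC\subset\BP TM$ which locally has an {\em adapted frame}. This is a linear map $v\mapsto\xi_v$ from $V$ to vector fields, injective at each point, with $\widehat\sC_x=\{\xi_z(x)\mid z\in\widehat Z\}$. The $\xi_v$ span a distribution $D\subset TM$.
\item[(ii)] $\sC$ is {\em bracket-generating} if iterated brackets of sections of $D$ span $TM$ at every point.
\item[(iii)] A {\em conic connection} is a line subbundle of $T\sC$ whose fiber at $\alpha\in\sC_x$ projects onto the line $\widehat\alpha\subset T_xM$. It is {\em characteristic} if, for every local section $f$ of it and every vertical vector field $w$ on $\sC$, the value of $[[w,f],f]$ at each $\alpha\in\sC_x$ projects into $T_\alpha\widehat\sC_x$.
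\end{itemize}
\end{definition}

Let $\sT:=\sO(TM)\oplus\sO(\fe)$, where $\sO(\fe)$ is the sheaf of $\fe$-valued functions, with the Lie bracket
$$[\xi+Y,\xi'+Y']=[\xi,\xi']+\xi(Y')-\xi'(Y)+[Y,Y'].$$
A map $g:M\to P$ acts on $\sT$ by the {\em gauge transformation}
$$\xi+Y\longmapsto\xi+g^{-1}\cdot Y+g^{-1}\xi(g),$$
which preserves the bracket.

\begin{definition}\label{d.Lax}
Take an adapted frame and a map $A:M\to\Hom(V,\fe^0)$. Define an $\fe$-valued form $\omega$ on $D$ and sections $E_v$ of $\sT$ by
$$\omega(\xi_v)=v+A_v,\qquad E_v=\xi_v+v+A_v .$$
For $y=\sum v_a\wedge w_a\in\wedge^2V$, put $E_y:=\sum[E_{v_a},E_{w_a}]$. We extend $v\mapsto E_v$ and $y\mapsto E_y$ linearly over $\sO_M$. We call $\omega$ a {\em Lax connection} if $E_y$ is an $\sO_M$-linear combination of the $E_v$ for every $y\in S$.
\end{definition}

Gauge transformations take Lax connections to Lax connections. The $G_0$-component of the transformation changes the adapted frame.

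\begin{theorem}\label{t.Lax}
A germ of $Z$-isotrivial cone structure admits a characteristic conic connection if and only if it admits a Lax connection. Any two Lax connections differ by a gauge transformation.
\end{theorem}

\begin{proof}
Fix an adapted frame, and use it to identify $\check\sC$ with $M\times\check Z$. Write $A^k$ for the component of $A$ in $\fe_k$. The component $A^0$ gives the vector field $f=\xi_z-(A^0_zz)\p_z$ on $M\times\check Z$, whose direction descends to a conic connection. Two conic connections differ by a family of sections of $TZ(1)$. So every conic connection arises in this way, by Lemma \ref{l.torsion} (i).

The vertical tangent spaces are spanned by the fields $w=(az)\p_z$ with $a\in\fe_0$. Put $u=az$. Then
$$[w,f]=\xi_u+u'\p_z,\qquad u'=-A^0_uz+[a,A^0_z]z\in T_z\widehat Z .$$
The projection of $[[w,f],f]$ to $TM$ is $[\xi_u,\xi_z]+\xi_{u'+aA^0_zz}$, where $u$ and $z$ are treated as constants in the bracket. Since $aA^0_zz\equiv A^0_zu$ modulo $T_z\widehat Z$, the conic connection is characteristic if and only if
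\begin{equation}\label{e.char}
[\xi_z,\xi_u]-\xi_{A^0_zu-A^0_uz}\in\xi(T_z\widehat Z)\quad\mbox{ for all }z\in\check Z,\ u\in T_z\widehat Z .
\end{equation}
For a Lax connection the left-hand side is zero. This proves one implication.

Conversely, assume (\ref{e.char}). By Lemma \ref{l.S} (ii), for $y\in S$ the vector field part of $E_y$ is $\xi_{c(y)}$, for a map $c:M\to\Hom(S,V)$ which does not depend on $A$. Define the curvature
$$\kappa(y):=E_y-E_{c(y)}\in\sO(\fe^{-1}).$$
We want $\kappa=0$. Changing $A^{k+1}$ by $\varphi$ changes the component $\kappa_k$ by $\p\varphi$ and leaves the lower components unchanged. We have $\kappa_{-1}=\p A^0-c$. By (\ref{e.char}) and Lemma \ref{l.torsion} (ii), we can modify $A^0$ so that $\kappa_{-1}=0$.

Suppose that $\kappa$ has values in $\fe^k$ for some $k\geq0$. Let $\sum v_a\otimes y_a\in S_3$. The Jacobi identity gives $\sum[E_{v_a},E_{y_a}]=0$. Substituting $E_{y_a}=E_{c(y_a)}+\kappa(y_a)$, we obtain
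$$E_y+E_w+\sum[E_{v_a},\kappa(y_a)]=0,\qquad y=\sum v_a\wedge c(y_a),\quad w=\sum\xi_{v_a}(c(y_a)).$$
The $\fe_{-2}$-component of this equation says that $y$ has values in $S$. So the equation becomes
$$E_{w+c(y)}+\kappa(y)+\sum[E_{v_a},\kappa(y_a)]=0 .$$
Its vector field part gives $w+c(y)=0$. Its $\fe_{k-1}$-component then gives $\sum[v_a,\kappa_k(y_a)]=0$, that is, $\p\kappa_k=0$. Since $H^2_{k+2}=0$, we can modify $A^{k+1}$ so that $\kappa_k=0$. Each modification is obtained by applying a fixed linear map to $\kappa_k$, so all of them are holomorphic on the same open set. Induction on $k$ yields a Lax connection.

Given two Lax connections, a gauge transformation with values in $G_0$ makes their frames equal. If $A'-A$ then has values in $\fe^k$ with leading term $\varphi$, the vanishing of both curvatures gives $\p\varphi=0$. Since $H^1_{k+1}=0$, we have $\varphi=\p\eta$ for a map $\eta:M\to\fe_{k+1}$. The gauge transformation $\exp\eta$ removes $\varphi$. The product of these transformations over all $k$ converges degree by degree.
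\end{proof}

\section{Holonomy algebras of Lax connections}\label{s.holonomy}

\begin{definition}\label{d.admissible}
A Lie subalgebra $\Gamma\subset\fe$ is {\em admissible} if $\Gamma\cap\fe^{-1}=0$ and $\fe/(\Gamma+\fe^0)$ is finite-dimensional. The dimension of this quotient is the {\em index} of $\Gamma$.
\end{definition}

Let $\omega$ be a Lax connection on a bracket-generating cone structure. Let $\sH\subset\sT$ be the $\sO_M$-module generated by all iterated brackets of the $E_v$. Denote by $\sH_x\subset T_xM\oplus\fe$ the space of values of its sections at $x$. We call $\Gamma_x:=\sH_x\cap\fe$ the {\em holonomy algebra} at $x$.

\begin{proposition}\label{p.holonomy}
The projection $\sH\to\sO_M\otimes\fe/\fe^0=\sO_M\otimes\fn$ is an isomorphism. The space $\Gamma_x$ is an admissible subalgebra. The relation $\sH_x$ induces an isomorphism
\begin{equation}\label{e.tangent}
T_xM\cong\fe/(\Gamma_x+\fe^0),
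\end{equation}
which carries $\widehat\sC_x$ to the image of $\widehat Z\subset\fe_{-1}$.
\end{proposition}

\begin{proof}
Filter $\sH$ by the length of brackets. The graded object is a sheaf of $\sO_M$-Lie algebras generated by $V$. The relations $S$ hold in it because $\omega$ is a Lax connection. By Lemma \ref{l.S} (i), it is a quotient of $\sO_M\otimes\fn$. Taking the component in $\fe_{-i}$ of a bracket of length $i$ gives a left inverse of the quotient map. This proves the first assertion.

The projection $\sH_x\to T_xM$ is surjective, since $\sC$ is bracket-generating, and its kernel is $\Gamma_x$. This gives (\ref{e.tangent}). An element of $\sH_x$ whose $\fe$-part lies in $\fe^{-1}$ has the form $E_v(x)$, and $\xi_v(x)\neq0$ for $v\neq0$. So $\Gamma_x\cap\fe^{-1}=0$. Finally, if two sections of $\sH$ have values $Y,Y'\in\fe$ at $x$, then their bracket has value $[Y,Y']$ there. So $\Gamma_x$ is a subalgebra.
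\end{proof}

By Theorem \ref{t.Lax}, the $P$-orbit of $\Gamma_x$ depends only on the germ of $\sC$ at $x$. This section is devoted to the proof of the following.

\begin{theorem}\label{t.holonomy}
The holonomy algebra gives a bijection between isomorphism classes of germs of bracket-generating $Z$-isotrivial cone structures admitting a characteristic conic connection and $P$-orbits of admissible subalgebras of $\fe$.
\end{theorem}

A {\em chain} is a sequence $z_1,\dots,z_r\in\check Z$. Each $\ad z_i$ is nilpotent on $\fe$. So
$$h(b):=\exp(b_1\ad z_1)\cdots\exp(b_r\ad z_r),\qquad b\in\C^r,$$
is a polynomial family of automorphisms of $\fe$, which shift the filtration by a bounded amount. The $\fl$-valued form $\mu:=h^{-1}\rd h$ on $\C^r$ satisfies $\rd\mu+\frac12[\mu,\mu]=0$. For a subalgebra $\Gamma$, put $\Gamma_b:=h(b)^{-1}\Gamma$.

\begin{lemma}\label{l.chain}
For every $d$, there are a chain and a point $b^*\in\C^r$ such that $h(\ep b^*)=1$ for all $\ep\in\C$, and the image of $\mu$ at $\ep b^*$ contains $\fl_{-1}\oplus\dots\oplus\fl_{-d}$ for all $\ep\neq0$.
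\end{lemma}

\begin{proof}
Consider the chain $z_1,\dots,z_k,z_k,\dots,z_1$ at the point $(b_1,\dots,b_k,-b_k,\dots,-b_1)$. There $h=1$, and the image of $\mu$ contains
$$\exp(b_1\ad z_1)\cdots\exp(b_{k-1}\ad z_{k-1})\,z_k .$$
As all the data vary, these vectors span a space containing every bracket $[z_1,[z_2,\dots,z_k]]$, hence all of $\fn$. Concatenating finitely many such chains proves the claim for $\ep=1$. The automorphism which multiplies $\fl_i$ by $\ep^{-i}$ gives it for the other $\ep$.
\end{proof}

\begin{lemma}\label{l.open}
Let $\Gamma$ be admissible and let $C\subset\fn$ be a complement of $\Gamma+\fe^0$ containing $V$. If $h(b_0)=1$, then $\fe=\Gamma_b\oplus C\oplus\fe^0$ for $b$ near $b_0$, and the projections depend holomorphically on $b$. In particular, $\Gamma_b$ is admissible and has the same index as $\Gamma$.
\end{lemma}

\begin{proof}
For large $k$, the spaces $h(b)(C+\fe^0)$ lie between $\fe^k$ and $\fe^{-k}$. Modulo $\fe^k$ they form a subbundle of $\fe^{-k}/\fe^k$. Indeed, they are the images of a holomorphic family of linear maps induced by $h(b)$, and also the kernels of one induced by $h(b)^{-1}$, so their dimension is constant. This subbundle maps isomorphically to the finite-dimensional space $\fe/(\Gamma+\fe^k)$ at $b_0$, hence near $b_0$. So $\fe=\Gamma\oplus h(b)(C+\fe^0)$, with holomorphic projections.
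\end{proof}

\begin{definition}\label{d.slice}
Let $\Gamma$ be admissible. Choose $d$ such that $\fl_{-1}\oplus\dots\oplus\fl_{-d}$ surjects onto $\fe/(\Gamma+\fe^0)$, and take a chain as in Lemma \ref{l.chain}. A {\em slice} is a germ of submanifold $M_\Gamma\subset\C^r$ at a point $b_0=\ep b^*$ such that $\mu:T_{b_0}M_\Gamma\to\fe/(\Gamma+\fe^0)$ is an isomorphism. Slices exist for every $\ep\neq0$. By Lemma \ref{l.open}, $\mu$ identifies $T_bM_\Gamma$ with $\fe/(\Gamma_b+\fe^0)$ for $b$ near $b_0$. The images of $\widehat Z\subset\fe_{-1}$ define a $Z$-isotrivial cone structure on $M_\Gamma$.
\end{definition}

\begin{proposition}\label{p.exist}
The cone structure on $M_\Gamma$ is bracket-generating. It has a Lax connection whose holonomy algebra at $b$ is $\Gamma_b$.
\end{proposition}

\begin{proof}
Let $\sH'\subset\sT$ consist of the sections $\xi+\mu(\xi)+\gamma$ with $\gamma(b)\in\Gamma_b$. It is closed under brackets, because $\mu$ is flat and the family $\Gamma_b$ is parallel for $\rd+\ad\mu$. The projection $\sH'\to\sO\otimes\fn$ is an isomorphism by Lemma \ref{l.open}. The preimages of the $v\in V$ have the form $E_v=\xi_v+v+A_v$ for an adapted frame $\xi$. For $y\in S$, the section $E_y$ of $\sH'$ has its $\fe$-part in $\fe^{-1}$, so it is a combination of the $E_v$. We thus have a Lax connection with $\sH\subset\sH'$. Comparing leading terms gives $\sH=\sH'$, and the assertions follow.
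\end{proof}

To compare an arbitrary structure with a slice, we move along chains of geodesics.

\begin{lemma}\label{l.flow}
Let $\omega$ be a Lax connection on $M$ and let $z\in\check Z$. Any germ of map $(x,g):(B,0)\to M\times P$ extends to $B\times(\C,0)$, with coordinate $\tau$ on $\C$, so that $\p_\tau x\in D$ and
$$g^{-1}\cdot\omega(\p_\tau x)+g^{-1}\p_\tau g=z .$$
\end{lemma}

\begin{proof}
Write $g=g_0g_+$ with $g_0\in G_0$ and $g_+\in\exp(\fe^1)$. Extend $g_+$ independently of $\tau$, and extend $x$ and $g_0$ by solving
$$\p_\tau x=\xi_{g_0z},\qquad\p_\tau g_0=-A^0_{g_0z}(x)\,g_0 .$$
In the gauge $g_0$, the connection takes values in $z+\fe^1$ on $\p_\tau$. So in the gauge $g_0g_+$, its value $a$ lies in $z+(\fq\cap\fe^0)$, with $\fq$ as in Notation \ref{n.q}.

Solve $q^{-1}\p_\tau q=a$, $q|_{\tau=0}=1$, in the group of $\fq$. This is an ordinary differential equation in the reductive quotient, followed by successive integrations in $\fq_+$. Near $\tau=0$ we can factor $q=\exp(\tau'\ad z)\,p$ with $p\in P$. Here $\tau'$ is a function with $\tau'=0$ and $\p_\tau\tau'=1$ along $\tau=0$. In the gauge $g_0g_+p^{-1}$, the connection has the value $(\p_\tau\tau')z$. It remains to take $\tau'$ as the new coordinate.
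\end{proof}

\begin{proposition}\label{p.unique}
Let $\Gamma=\Gamma_{x_0}$ be the holonomy algebra of a Lax connection on a bracket-generating cone structure on $M$. For small $\ep\neq0$, every slice $M_\Gamma$ at $\ep b^*$ is isomorphic, with its cone structure, to the germ $(M,x_0)$.
\end{proposition}

\begin{proof}
Near $x_0$, choose an $\fe$-valued one-form $\Omega$ with $\xi+\Omega(\xi)\in\sH$ for all $\xi$. It induces (\ref{e.tangent}). Put $\sI:=\sH\cap\sO(\fe)$; its space of values at $x$ is $\Gamma_x$. Since $\sH$ is closed under brackets, $\sI$ is a sheaf of Lie algebras, is stable under $\rd+\ad\Omega$, and contains the values of $\rd\Omega+\frac12[\Omega,\Omega]$. By Proposition \ref{p.holonomy}, $\sO(\fe)=\sI\oplus\sO(C\oplus\fe^0)$ for a finite-dimensional $C\subset\fn$.

Apply Lemma \ref{l.flow} successively to $z_1,\dots,z_r$, starting from $(x_0,1)$. This gives a germ $(x,g):(\C^r,0)\to M\times P$. Let $\Omega'$ and $\sI'$ be obtained from $\Omega$ and $\sI$ by pulling back by $x$ and applying the gauge transformation $g$. They have the three properties just listed, and $\sO(\fe)/\sI'$ is a product of copies of $\sO$. We claim that
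\begin{equation}\label{e.claim}
h^{-1}\gamma\in\sI'\ \mbox{ for all }\gamma\in\Gamma,\qquad\Omega'(\p_i)-\mu(\p_i)\in\sI'\ \mbox{ for all }i,
\end{equation}
where $\p_i=\p/\p b_i$. We use induction on $r$, the case $r=0$ being trivial. By construction $\Omega'(\p_r)-z_r\in\sI'$, and $\mu(\p_r)=z_r$. So $\nabla:=\p_r+\ad z_r$ preserves $\sI'$ and acts on $\sO(\fe)/\sI'$. We have $\nabla(h^{-1}\gamma)=0$ and $\nabla\mu(\p_i)=0$. Also $\nabla\Omega'(\p_i)\in\sI'$, because the curvature of $\Omega'$ has values in $\sI'$. Thus the classes of $h^{-1}\gamma$ and of $\Omega'(\p_i)-\mu(\p_i)$, $i<r$, are killed by $\nabla$. They vanish on $b_r=0$ by induction. If such a class is divisible by $b_r^k$ with $k\geq1$, applying $\nabla$ shows that it is divisible by $b_r^{k+1}$. So these classes are zero, proving (\ref{e.claim}).

Take $\ep$ so small that the segment from $0$ to $b_0=\ep b^*$ lies in the domain of $(x,g)$. By (\ref{e.claim}), $\Gamma_b\subset g^{-1}\cdot\Gamma_{x(b)}$, and for every tangent vector $w$ at $b$,
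\begin{equation}\label{e.dx}
g^{-1}\cdot\Omega(\rd x(w))\equiv\mu(w)\mod g^{-1}\cdot\Gamma_{x(b)}+\fe^0 .
\end{equation}
On the segment $h=1$, so $\mu$ vanishes on its tangent vectors. By (\ref{e.dx}) and (\ref{e.tangent}), $x$ is constant on it, and $x(b_0)=x_0$. For $b$ near $b_0$, the algebras $\Gamma_b$ and $g^{-1}\cdot\Gamma_{x(b)}$ are admissible of the same index by Lemma \ref{l.open}, so they are equal. Then (\ref{e.dx}) shows that $x:M_\Gamma\to M$ is a local isomorphism. It preserves the cones, because $P$ preserves $\widehat Z\subset\fe^{-1}/\fe^0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.holonomy}]
The map is surjective by Proposition \ref{p.exist} and Theorem \ref{t.Lax}. Suppose two germs have holonomy algebras in the same $P$-orbit. After a constant gauge transformation, both algebras are equal to one $\Gamma$. By Proposition \ref{p.unique}, both germs are isomorphic to the same slice.
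\end{proof}

\section{Curves associated with admissible subalgebras}\label{s.curve}

\begin{definition}\label{d.Hecke}
A {\em Hecke datum} is a quadruple $(\Sigma,o,\sA,\fa)$ with the following properties.
\begin{itemize}
\item[(i)] $\Sigma$ is an integral projective curve, $o$ is a nonsingular point, and $\sA$ is a torsion-free coherent sheaf of $\sO_\Sigma$-Lie algebras. A rational function which preserves $\sA$ on a Zariski-open set is regular there.
\item[(ii)] The completion of $\sA$ at $o$ is isomorphic to $\fl^0$, compatibly with an isomorphism $\widehat\sO_{\Sigma,o}\cong\C[[s]]$. Such an isomorphism embeds $\Gamma^\circ:=H^0(\Sigma\setminus o,\sA)$ in $\fl$, and gives
$$H^0(\Sigma,\sA)=\Gamma^\circ\cap\fl^0,\qquad H^1(\Sigma,\sA)=\fl/(\Gamma^\circ+\fl^0)=\fe/(\Gamma^\circ+\fe^0).$$
\item[(iii)] $\fa=\Gamma/\Gamma^\circ$ for a Lie subalgebra $\Gamma\subset\fe$ with $\Gamma\cap\fl=\Gamma^\circ$.
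\item[(iv)] $H^0(\Sigma,\sA)=0$, and the natural map $V\oplus\fa\to H^1(\Sigma,\sA)$ is injective.
\end{itemize}
An isomorphism of Hecke data is an isomorphism of the triples $(\Sigma,o,\sA)$ which matches the algebras $\fa$.
\end{definition}

The last sentence requires a comment. An automorphism of $\fl^0$ which is semilinear over $\C[[s]]$ preserves the radical $\fl^1$ and its lower central series $\fl^i$. It therefore extends to a filtered automorphism of $\fl$, and then of $\fe$, which is the algebra of derivations of $\fl$ lying over $\fd$. By Lemma \ref{l.P}, it belongs to $P$. Conversely, an element of $P$ preserves $\fl$, the closed ideal generated by $\fn$. It is semilinear, because $\C((s))$ is the centroid of $\fl$. So changing the isomorphism in (ii) amounts to acting on $\Gamma$ by $P$.

Condition (iv) says exactly that $\Gamma$ is admissible. The {\em Hecke structure} of the datum is the cone structure on $M_\Gamma$. It is independent of the choices by Theorem \ref{t.holonomy}.

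\begin{remark}\label{r.torsor}
Gluing $\Gamma^\circ$ to the lattice $h(b)\fl^0$ gives a family of sheaves $\sA_b$ over $M_\Gamma$. Its Kodaira--Spencer map is induced by $\mu$, and identifies $T_bM_\Gamma$ with $H^1(\Sigma,\sA_b)/\fa$. The cones are tangent to the Hecke curves, which are given by the lattices $h(b)\exp(\tau\ad z)\fl^0$ for $z\in\check Z$. Suppose that $\fa=0$ and that $\sA$ is the Lie algebra of a smooth affine group scheme which is parahoric at $o$. Then the loops $h(b)$ define torsors under this group scheme, and $M_\Gamma$ is the base of the versal deformation of the trivial torsor.
\end{remark}

\begin{theorem}\label{t.curve}
Every admissible subalgebra $\Gamma\subset\fe$ comes from a unique Hecke datum. Consequently, Hecke structures give a bijection between isomorphism classes of Hecke data and of germs of bracket-generating $Z$-isotrivial cone structures admitting a characteristic conic connection. Moreover,
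\begin{itemize}
\item[(i)] $\fa$ is a Lie algebra of vector fields on $\Sigma$ vanishing at $o$, so $\dim\fa\leq2$, and $\fa=0$ unless $\Sigma$ is rational;
\item[(ii)] on a connected manifold, $(\Sigma,o)$ and $\sA|_{\Sigma\setminus o}$ are independent of the point, up to isomorphism.
\end{itemize}
\end{theorem}

We need two lemmata. Let $\Gamma$ be admissible and put $\Gamma^\circ:=\Gamma\cap\fl$. Denote by $\gr\Gamma\subset\fn$ the span of the leading terms of elements of $\Gamma$. It contains $\fl_{-i}$ for all large $i$.

\begin{lemma}\label{l.lattice}
The space $\gr\Gamma^\circ$ contains $\fl_{-i}$ for all large $i$.
\end{lemma}

\begin{proof}
Consider the Lie polynomial
$$L(x_1,\dots,x_4;y)=\sum_{\pi\in\mathfrak S_4}{\rm sgn}(\pi)\,\ad x_{\pi(1)}\cdots\ad x_{\pi(4)}\,y .$$
It vanishes on vector fields in one variable. Indeed, it is then a differential polynomial of total order four, while a nonzero one alternating in four arguments has order at least $0+1+2+3$. So the values of $L$ on $\Gamma$ lie in $\Gamma^\circ$.

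On the other hand, $L$ does not vanish on $\fg$, which contains $\mathfrak{sl}_3$. Take $x_2=E_{12}$, $x_4=E_{13}$, and diagonal matrices $x_1,x_3$ such that $[x_1,x_2]=x_2$, $[x_3,x_4]=x_4$ and $[x_1,x_4]=[x_3,x_2]=0$. Then
$$L(x_1,\dots,x_4;E_{21})=2[E_{12},[E_{13},E_{21}]]\neq0 .$$
By multilinearity, $L$ is nonzero on some five eigenvectors of $\sigma$. Multiplied by suitable negative powers of $t$, these are leading terms of elements of $\Gamma$. Hence $\Gamma^\circ\neq0$.

Since $\Gamma^\circ$ is an ideal of $\Gamma$, the nonzero graded space $\gr\Gamma^\circ$ is stable under brackets with $\fl_{-i}$ for all large $i$. The lemma now follows from the simplicity of $\fg$.
\end{proof}

\begin{lemma}\label{l.multiplier}
The ring $R:=\{f\in\C((s))\mid f\Gamma^\circ\subset\Gamma^\circ\}$ satisfies $R\cap\C[[s]]=\C$. It contains elements of every sufficiently large pole order.
\end{lemma}

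\begin{proof}
If $0\neq f\in R\cap s\C[[s]]$ and $0\neq\gamma\in\Gamma^\circ$, then $f^k\gamma\in\Gamma\cap\fe^0$ for large $k$, which is impossible. This proves the first assertion.

There is a multilinear noncommutative polynomial $\Phi$ which is not zero on $\End(\fg)$, and whose values on $\End(\fg)\otimes K$ are scalars for every commutative $\C$-algebra $K$; see \cite{Fo}. As $\fg$ is simple, $\End(\fg)$ is spanned by products of operators $\ad x$, where the $x$ are eigenvectors of $\sigma$. So $\Phi$ has a nonzero value on some such products. By Lemma \ref{l.lattice}, we may replace each $x$ by an element of $\Gamma^\circ$ with leading term $xt^{-i}$, for any large $i$ in the appropriate class modulo $m$. The value of $\Phi$ becomes a scalar $f\in\C((t))$ with $f\Gamma^\circ\subset\Gamma^\circ$. This inclusion forces $f\in\C((s))$. The pole order of $f$ in $t$ is the sum of the exponents $i$, and we can increase it by any multiple of $m$.
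\end{proof}

\begin{proof}[Proof of Theorem \ref{t.curve}]
We apply the Krichever dictionary (\cite{Mu}; see Section 2.3 of \cite{Ab} for algebras). By Lemma \ref{l.multiplier}, the Proj of the graded ring $\bigoplus_k(R\cap s^{-k}\C[[s]])$ is an integral projective curve $\Sigma={\rm Spec}(R)\cup\{o\}$. The point $o$ is nonsingular, with completed local ring $\C[[s]]$. By Lemma \ref{l.lattice}, $\gr\Gamma^\circ$ is finitely generated of rank $\dim\fg$ over $\gr R$. So $\Gamma^\circ$ is a finitely generated torsion-free $R$-module with $\Gamma^\circ\otimes_R\C((s))=\fl$. Gluing it to $\fl^0$ gives a sheaf $\sA$, and with $\fa=\Gamma/\Gamma^\circ$ we obtain a Hecke datum.

For any Hecke datum giving $\Gamma$, the generic fiber of $\sA$ is central simple over $\C(\Sigma)$, since it becomes $\fl$ over $\C((s))$. So the elements of $R$ are rational functions, and $\sO(\Sigma\setminus o)=R$ by Definition \ref{d.Hecke} (i). This proves uniqueness. The bijection follows from Theorem \ref{t.holonomy}.

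The algebra $\fa$ embeds in $\fd$. Let $Y\in\Gamma$ have image $\vartheta\in\fd$. For $f\in R$ and $\gamma\in\Gamma^\circ$,
$$\vartheta(f)\gamma=[Y,f\gamma]-f[Y,\gamma]\in\Gamma^\circ .$$
So $\vartheta$ preserves $R$, and is a vector field on $\Sigma$ vanishing at $o$. It lifts to the normalization of $\Sigma$, which gives (i). By Propositions \ref{p.exist} and \ref{p.unique}, the holonomy algebras at nearby points are $P$-conjugate to the algebras $h(b)^{-1}\Gamma$. Since $h(b)$ is $\C((s))$-linear on $\fl$, this gives (ii).
\end{proof}

This completes the proof of Theorem \ref{t.main}. In the next example we write $\fl_{\leq k}=\bigoplus_{i\leq k}\fl_i$.

\begin{example}\label{ex.sym}
The flat structure on $V$ has the Lax connection given by the tautological $\fl_{-1}$-valued form, and $\Gamma=\fl_{\leq-2}$.

Let $m=2$ and let $G/K$ be the corresponding symmetric space. Pull back the Maurer--Cartan form of $G$ by a local section, and decompose it as $\theta_0+\theta_1$ along $\fg_0\oplus\fg_1$. The form $\theta_0+t^{-1}\theta_1$ has curvature $\frac12(t^{-2}-1)[\theta_1,\theta_1]$, which vanishes on $S$. So it is a Lax connection, and $\Gamma=(t^{-2}-1)\fl_{\leq0}$. In both cases $\Sigma=\BP^1$.
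\end{example}

\begin{proof}[Proof of Theorem \ref{t.genus1}]
Put $N=\dim\fg$. Let $\Sigma'$ be the normalization of $\Sigma$, and let $g$ be its genus. Let $\sA'$ be the pull-back of $\sA$ to $\Sigma'$ modulo torsion, and let $\ell$ be the colength of $\sA$ in the direct image of $\sA'$. The Killing form gives an injection of $\sA'$ into its dual. If $\Delta$ is the length of the cokernel, then $\deg\sA'=-\Delta/2$. By Riemann--Roch,
\begin{equation}\label{e.RR}
\dim M+\dim\fa=h^1(\Sigma,\sA)=N(g-1)+\Delta/2+\ell .
\end{equation}
The dual lattice of $\fl^0$ is $\fl^{1-m}$, so the point $o$ contributes $N-\dim\fk$ to $\Delta$.

Suppose that $\dim M=\dim V$ and $g\geq1$. Then $\fa=0$, and (\ref{e.RR}) gives $g=1$ and $N-\dim\fk\leq2\dim V$. If $m\geq4$, then $\fg_1,\fg_{-1},\fg_{-2}$ are distinct nonzero eigenspaces, and the first two have dimension $\dim V$. This contradicts the inequality.

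Now let $m=2$. Take a Borel subalgebra $\fb^+\subset\fg$ and the nilradical $\fu^-$ of an opposite one. For $c\neq1$ close to $1$, define
$$\Gamma(c):=\{\gamma\in\fl_{\leq0}\mid\gamma|_{t=1}\in\fb^+,\ \gamma|_{t=c}\in\fu^-\}.$$
This subalgebra has codimension $N$ in $\fl_{\leq0}$. It meets the $N$-dimensional space $\fk\oplus V$ only in zero, because $\fb^+\cap\fu^-=0$ and $c$ is close to $1$. So it is admissible of index $\dim V$. Its curve is the $s$-line, with $o=0$. Away from $o$, the Killing form degenerates exactly at $s=\infty,1,c^2$. The lengths there are $N-\dim\fk$, $N-{\rm rk}\,\fg$ and $N+{\rm rk}\,\fg$, which are distinct. Hence $c^2$ is an invariant of the structure, at every point by Theorem \ref{t.curve} (ii).
\end{proof}

\section{Hecke structures arising from minimal rational curves}\label{s.vmrt}

Let $X$ be a smooth projective variety. A {\em family of minimal rational curves} is an irreducible component $\sK$ of ${\rm RatCurves}(X)$ such that the space $\sK_x$ of members through a general point $x$ is nonempty and projective. Their tangent directions at $x$ form the VMRT $\sC_x\subset\BP T_xX$. We use three results of Hwang and Mok; the first two are stated in this form in Section 8 of \cite{HL}.

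\begin{theorem}\label{t.HM}
Assume that the VMRT at a general point is smooth, irreducible and not linear.
\begin{itemize}
\item[(i)] {\rm(\cite{HM04})} The members of $\sK$ define a characteristic conic connection on the VMRT-structure over a Zariski-open subset of $X$.
\item[(ii)] {\rm(\cite{HM01})} If the VMRT-structures of $(X,\sK)$ and $(X',\sK')$ are isomorphic on some connected open subsets, then a member of $\sK$ and a member of $\sK'$ have biholomorphic neighborhoods. If $b_2(X)=b_2(X')=1$, the local isomorphism extends to an isomorphism $X\cong X'$.
\item[(iii)] {\rm(\cite{HM98})} If $b_2(X)=1$, the VMRT-structure is bracket-generating at general points.
\end{itemize}
\end{theorem}

\begin{theorem}\label{t.vmrt}
Suppose that the VMRT-structure of $(X,\sK)$ is $Z$-isotrivial and bracket-generating at general points. Then its germ at a general point is the Hecke structure of a unique Hecke datum, and the pointed curve $(\Sigma,o)$ is independent of the point. If another such pair $(X',\sK')$ has an isomorphic Hecke datum at one of its general points, then the conclusions of Theorem \ref{t.HM} (ii) hold.
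\end{theorem}

\begin{proof}
By Theorem \ref{t.HM} (i), Theorem \ref{t.curve} applies on a connected Zariski-open subset of $X$. Isomorphic data give isomorphic germs of cone structures, to which Theorem \ref{t.HM} (ii) applies.
\end{proof}

It remains to prove Theorem \ref{t.vmrt1} (c).

\begin{theorem}\label{t.realize}
Let $(\Sigma,o)$ be a nonsingular pointed projective curve. For each $Z$ of affine type, there is a pair $(X,\sK)$ as in Theorem \ref{t.vmrt} whose pointed curve is $(\Sigma,o)$.
\end{theorem}

\begin{proof}
Let $s$ be a rational function on $\Sigma$ with a simple zero at $o$. Adjoining $t=s^{1/m}$ gives a cyclic cover $\pi:\widetilde\Sigma\to\Sigma$, totally ramified at one point $\tilde o$ over $o$. Let $G$ be the adjoint group of $\fg$. The group $\Z/m$ acts on $G$-bundles on $\widetilde\Sigma$, through the deck transformations and $\sigma$.

The twisted affine flag variety $G((t))^\sigma/G[[t]]^\sigma$ parametrizes modifications at $\tilde o$ of the trivial equivariant bundle. For $z\in\check Z$, the orbit of the base point under the group of $\fq\cap\fl$ is a projective line with tangent direction $z$. These lines form a family parametrized by $Z$ and invariant under $G[[t]]^\sigma$. So they are defined for every equivariant bundle having the same local type at $\tilde o$. We call them Hecke lines.

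Choose a connected invariant open substack $U$ of finite type in the stack of $G$-bundles, containing all Hecke lines through the trivial bundle. Let $I=k\pi^{-1}(o')$ for an unramified point $o'$. For large $k$, the bundles $F\in U$ with a trivialization along $I$ form a smooth quasi-projective variety (Lemma 3.1 (a) of \cite{Va}, whose proof works over any field). We may also assume that $H^0(\widetilde\Sigma,\ad F(\tilde o-I))=0$ for all $F\in U$.

Let $X^\circ$ be the component, through the trivial bundle, of the fixed locus of $\Z/m$ in this variety. It is smooth. Its points are equivariant bundles with level structure, and their local type at $\tilde o$ is constant. The tangent space at $F$ is $H^1(\Sigma,\sA_F)$, where $\sA_F$ is the sheaf of invariants in $\pi_*\ad F(-I)$. By the choice of $k$, the quadruple $(\Sigma,o,\sA_F,0)$ is a Hecke datum. By Remark \ref{r.torsor}, its slice maps isomorphically onto a neighborhood of $F$, and the cones correspond to the directions of Hecke lines. By properness, all Hecke lines through a general point of $X^\circ$ lie in $X^\circ$. They are immersed, since $V\to T_FX^\circ$ is always injective.

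Put $p=\dim Z$ and $n=\dim X^\circ$. We claim that $TX^\circ$ has degree $p+2$ on a Hecke line. We may take $z=f_\nu$. The points $y$ of the line correspond to the translates $\fl^0_y$ of $\fl^0$ under the ${\rm SL}_2$ of the node $\nu$. All of these contain the ${\rm SL}_2$-stable lattice $\Lambda=\fq_+\cap\fl$. So there is an exact sequence
$$0\longrightarrow\fl^0_y/\Lambda\longrightarrow\fl/(\Gamma^\circ+\Lambda)\longrightarrow T_yX^\circ\longrightarrow0$$
of vector bundles on the line, with trivial middle term. The first term is homogeneous. The nonzero weights of $\alpha_\nu^\vee$ on $\fl^0/\Lambda$ are $2$, on $e_\nu$, and $1$, on the $p$ root spaces of $\fk$ outside $\fb_z$. Hence the first term has degree $-(p+2)$, which proves the claim.

Let $X$ be a smooth projective compactification of $X^\circ$. A general Hecke line is free, so ${\rm RatCurves}(X)$ has dimension $(p+2)+n-3$ there. This is the dimension of the family of Hecke lines, which is therefore dense in a component $\sK$. For general $x$, the space $\sK_x$ has pure dimension $p$, and the Hecke lines through $x$ form a dense compact subset of it. So they are all of $\sK_x$. Thus $\sK$ is a family of minimal rational curves, and its VMRT-structure is the Hecke structure described above.
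\end{proof}

\end{document}
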